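\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Set-up}

\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\TT{\mathbb{T}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fc{\mathfrak{c}}
\def\fa{\mathfrak{a}}
\def\Qb{\overline{\QQ}_p}
\def\rhob{\bar\rho}
\def\chibar{\bar\chi}
\def\frob{\mathrm{Frob}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Sel{\mathrm{Sel}}
\def\diag{\mathrm{diag}}
\def\tH{\widetilde H}

\begin{document}

\title{Non-optimal levels of reducible mod $p$ Hilbert modular representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
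Let $F$ be a totally real field, $p$ any prime and $\rhob_0=\chibar_1\oplus\chibar_2$ a totally odd mod $p$ representation of $G_F$. Suppose that $\chibar_1\chibar_2^{-1}$ is neither the cyclotomic character nor its inverse. We prove that the level of a Hilbert newform lifting $\rhob_0$ can be raised at any finite set of primes satisfying the level raising condition, with prescribed inertial types, and without changing the weight or the types above $p$. For odd $p$ and ordinary forms of parallel weight $k>2$, we determine exactly which inertial types occur, in terms of one $L$-value. This removes the Selmer rank and congruence hypotheses from the level raising theorems of Deo, and gives the conjecture of Billerey--Menares over every totally real field.
\end{abstract}

\maketitle

\section{Introduction}

Fix a totally real field $F$, a prime $p$ and a semi-simple, totally odd representation $\rhob_0:G_F\to\GL_2(\overline\FF_p)$. Which ideals are levels of Hilbert newforms with residual representation $\rhob_0$? Local considerations give necessary conditions (Carayol \cite{Ca3}). For $F=\QQ$ and irreducible $\rhob_0$, Ribet \cite{Ri2} and Diamond \cite{Di} showed how to add one prime to the level, and Diamond and Taylor \cite{DT} proved that, under mild hypotheses, the local conditions suffice. The refinement in which one prescribes the inertial type at every prime is known over totally real fields under the Taylor--Wiles hypotheses (\cite{Ge}, \cite{EGPZ}).

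For reducible $\rhob_0$ the local conditions do not suffice, because there may be no cusp form at the lowest levels. We show that, unless $\rhob_0$ is a twist of the sum of the trivial and cyclotomic characters, the level can be raised freely as soon as one newform exists. In the ordinary case we also decide when that first newform exists.

\subsection{History}
Let $\omega_p$ be the mod $p$ cyclotomic character, and suppose first that $F=\QQ$. In weight $2$, the levels of $1\oplus\omega_p$ were studied by Mazur \cite{Maz}, Ribet and Yoo \cite{Yo}, Wake--Wang-Erickson \cite{WWE} and Lang--Wake \cite{LW}. In higher weight, Billerey and Menares (\cite{BM}, \cite{BM2}) treated the addition of one prime, and conjectured a description of all squarefree levels of $1\oplus\omega_p^{k-1}$. Fretwell and Roberts \cite{FR1} extended the conjecture to forms with character. Kumar and Mishra \cite{KM} studied levels with two prime factors, and Lang, Pollack and Wake \cite{LPW} count level raising congruences at primes congruent to $\pm1$ modulo $p$.

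The work closest to ours is that of Deo (\cite{De1}, \cite{De2}). Write $\rhob_0=\chibar_1\oplus\chibar_2$ and $\chibar=\chibar_1\chibar_2^{-1}$. For $p\ge5$ and $k>2$, \cite[Theorem 1.2]{De2} produces an ordinary eigenform of level $N\ell_1\cdots\ell_r$, new at each $\ell_i$. It assumes that a Selmer group of $\chibar^{-1}$ has dimension exactly $1$, that $p\nmid\phi(N\ell_1\cdots\ell_r)$, and that $\chibar=\omega_p$ locally at every $\ell_i$. Theorems 1.3 and 1.12 of the same paper allow one prime with $\chibar=\omega_p^{-1}$ locally, or one square factor, when the Selmer group vanishes.

Over totally real fields, Martin \cite{Mar} constructed Eisenstein congruences in weight $2$. Fretwell and Roberts \cite{FR2} added one prime in higher parallel weight, under further conditions on $p$ and on that prime. Dotto and Thorne \cite{DoT} raise and lower the level at auxiliary primes in the course of proving residually reducible modularity theorems.

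\subsection{Set-up and Main results}

\begin{setup}\label{setup}
$F$ is a totally real field of degree $d$ and $p$ is any prime. The characters $\chibar_1,\chibar_2:G_F\to\overline\FF_p^\times$ are continuous, and $\chibar=\chibar_1\chibar_2^{-1}$ sends every complex conjugation to $-1$. We put $\rhob_0=\chibar_1\oplus\chibar_2$ and
$$\cP=\{v\nmid p\ :\ \chibar|_{G_v}=\omega_p|_{G_v}\ \text{ or }\ \chibar|_{G_v}=\omega_p^{-1}|_{G_v}\}.$$
\end{setup}

This set-up is in force throughout; $\cP$ is the set of primes satisfying the level raising condition. A \emph{lift} is a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_2$ over $F$ whose $p$-adic representation $\rho_\pi$ has semi-simplified reduction $\rhob_0$. We call $\pi$ \emph{ordinary of weight $k$} if it has parallel weight $k>2$ and level prime to $p$, and its Hecke eigenvalues $a_v(\pi)$ for $v\mid p$ are $p$-adic units.

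A \emph{type} is a family $\tau=(\tau_v)_{v\nmid p}$, with almost all members trivial, where $\tau_v$ is the restriction to inertia of a continuous representation $G_v\to\GL_2(\Qb)$ with semi-simplified reduction $\rhob_0|_{G_v}$. Each lift has a type, which determines its level away from $p$. Put
$$\Sigma(\tau)=\{v\in\cP:\tau_v\text{ is not scalar}\},\qquad
\varepsilon_\tau=\prod_{v\nmid p}\det\tau_v:\cO_F^\times\to\Qb^\times,$$
where $\det\tau_v$ is viewed as a character of $\cO_v^\times$. We write $\Sigma(\pi)$ and $\varepsilon_\pi$ when $\tau$ is the type of $\pi$. As the central character of $\pi$ is trivial on global units, $\varepsilon_\pi$ is determined by the weight of $\pi$ and its inertial types above $p$.

\begin{thm}\label{thmA}
Let $\pi$ be a lift, and let $\tau$ be a type with $\Sigma(\pi)\subset\Sigma(\tau)$ and $\varepsilon_\tau=\varepsilon_\pi$. Suppose that one of the following holds:
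\begin{enumerate}[(a)]
\item $\chibar\ne\omega_p^{\pm1}$;
\item $\pi$ is ordinary of weight $k$, $[F(\zeta_p):F]>2$, and, if $F=\QQ$, then $(p-1)\nmid k$.
\end{enumerate}
Then there is a lift $\pi'$ of type $\tau$ with the same weight as $\pi$ and the same inertial type at every $v\mid p$. If $\pi$ is ordinary, then $\pi'$ can be chosen with $a_v(\pi')\equiv a_v(\pi)$ for all $v\mid p$.
\end{thm}

In particular, any finite set of primes of $\cP$ not dividing the level can be added to the level. Case (a) allows $p=2$ and $p=3$, any ramification of $p$ in $F$, non-parallel weights and non-ordinary forms.

Call $\tau$ \emph{balanced} if $\varepsilon_\tau$ has order prime to $p$. All balanced types have the same $\varepsilon_\tau$, since its reduction depends only on $\rhob_0$. For odd $p$, every type is balanced when $F=\QQ$; for any $F$, so is the type of a lift of parallel weight and level prime to $p$.

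For a finite set $S$ of primes not dividing $p$, let $\Sel_S\subset H^1(G_F,\chibar^{-1})$ consist of the classes which vanish on $G_v$ for $v\mid p$ and are unramified outside $S$.

\begin{thm}\label{thmB}
Let $p$ be odd and $k>2$. Suppose that $\chibar_2$ and $\chibar_1\omega_p^{1-k}$ are unramified above $p$ and that $\chibar\neq\omega_p^{-1}$. Let $\psi$ be the Teichm\"uller lift of $\chibar\omega_p^{1-k}$. For a balanced type $\tau$, the following are equivalent:
\begin{enumerate}
\item there is a lift $\pi$ of type $\tau$, ordinary of weight $k$, with $a_v(\pi)\equiv\chibar_2(\frob_v)$ for all $v\mid p$;
\item $L(1-k,\psi)\prod_{v\in\Sigma(\tau)}(1-\psi(v)q_v^k)\equiv0$;
\item $\Sel_{\Sigma(\tau)}\ne0$, or $\chibar|_{G_v}=1$ for some $v\mid p$.
\end{enumerate}
\end{thm}

When the weight and the behaviour at $p$ are left free, the $L$-value plays no role.

\begin{thm}\label{thmC}
Let $p$ be any prime and suppose that $\chibar\ne\omega_p^{\pm1}$. There is an integer $k$ such that every balanced type is the type of a lift of parallel weight $k$.
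\end{thm}

Theorem~\ref{thmB} has the following consequences for levels.

\begin{cor}\label{corA}
Let $p$, $k$ and $\rhob_0$ be as in Theorem~\ref{thmB}. Let $\fn$ be an ideal prime to $p$ and divisible by the prime-to-$p$ conductor of $\rhob_0$. Let $v_1,\dots,v_r\in\cP$ be distinct primes not dividing $\fn$, and let $e_i\in\{1,2\}$, with $e_i=1$ unless $q_{v_i}\equiv\pm1\pmod p$. Let $S$ be the set of primes dividing $\fn v_1\cdots v_r$. If $\Sel_S\neq0$, then there is a lift of parallel weight $k$ and level $\fn'\prod_iv_i^{e_i}$ for some $\fn'\mid\fn$.
\end{cor}

For $F=\QQ$ this contains Theorems 1.2, 1.3 and 1.12 of \cite{De2}. Indeed, $\Sel_S\neq0$ by hypothesis in the first, and by the Greenberg--Wiles formula, as observed there, in the other two.

\begin{cor}\label{corB}
Let $k>2$ and let $p>k+1$ be unramified in $F$. Let $\psi_1,\psi_2$ be Hecke characters of finite order prime to $p$, with conductors $\fc_1,\fc_2$, such that $\psi=\psi_1\psi_2^{-1}$ has sign $(-1)^k$ at every real place. Let $\fn$ be squarefree, with $p,\fc_1,\fc_2,\fn$ pairwise coprime. There is a newform of parallel weight $k$, level $\fc_1\fc_2\fn$ and character $\psi_1\psi_2$ with
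$$a_v\equiv\psi_2(v)+\psi_1(v)q_v^{k-1}\quad\text{for almost all }v$$
if and only if the following two conditions hold:
\begin{enumerate}[(i)]
\item $(1-\psi(v)q_v^k)(1-\psi(v)q_v^{k-2})\equiv0$ for all $v\mid\fn$;
\item $L(1-k,\psi)\prod_{v\mid\fn}(1-\psi(v)q_v^k)\equiv0$.
\end{enumerate}
\end{cor}

The case $F=\QQ$, $\psi_1=\psi_2=1$ is \cite[Conjecture 3.2]{BM}. The criterion with characters was proposed over $\QQ$ in \cite[Conjecture 1.1]{FR1}.

\begin{rem}
By Theorem~\ref{thmA}, if $\chibar\neq\omega_p^{\pm1}$, then the types occurring with a given weight and given types above $p$ are determined by the minimal sets $\Sigma(\pi)$. We determine these sets only in the situations of Theorems~\ref{thmB} and~\ref{thmC}. In general this is a level lowering problem, which we do not solve.
\end{rem}

\subsection{The case $\chibar=\omega_p^{\pm1}$}
Theorem~\ref{thmA} is false without (a) or (b). In the following examples $F=\QQ$, $p=5$, and exactly one requirement of (b) fails. The data can be read from the standard tables or from Eichler's trace formula, and are not used in any proof. Recall that if $2$ exactly divides the level, then $\frob_2$ has eigenvalues $a_2$ and $2a_2$.
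\begin{enumerate}
\item \emph{Weight $2$.} The newform of level $11$ lifts $1\oplus\omega_5$ and has $a_5=1$, but there is no newform on $\Gamma_0(22)$.
\item \emph{Weight divisible by $p-1$.} The newform of weight $4$ on $\Gamma_0(6)$ is ordinary and lifts $1\oplus\omega_5^3$. Both newforms of weight $4$ on $\Gamma_0(42)$ have $a_2=2$, so neither is a lift.
\item \emph{Non-ordinary forms.} The cusp form of weight $18$ and level $1$ lifts $\omega_5^2\oplus\omega_5^3$. The only newform of weight $18$ and level $2$ has $a_2=256$, so it is not a lift.
\end{enumerate}

\subsection{Sketch of the proofs of the main results}
The hypotheses of \cite{De2} serve to control a Galois deformation ring. We use no deformation rings and no modularity theorems. Instead we follow the method of Ribet and Diamond--Taylor, which adds one prime at a time on a quaternion algebra ramified at the primes already added.

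That method needs Ihara's lemma for Shimura curves. The proofs in \cite{DT} and \cite{MS} require an irreducible residual representation, so we prove the form that we need (Proposition~\ref{ihara}). Reducing the curve modulo an auxiliary prime $v$ shows that a class invariant under $\SL_2(F_\ell)$ is also invariant at $v$, for a Chebotarev set of $v$. Class field theory for quadratic subfields then gives invariance at every place.

The link between Ihara's lemma and supersingular points goes back to \cite{Ih}. An auxiliary prime is used to compare with a definite algebra in \cite{MS}; see also \cite{Ya} for unitary groups. The class field theory step adapts the use of almost strong approximation in tori by Prasad and Rapinchuk \cite{PR}.

The only remaining obstruction to level raising lies in $H^0$ and $H^1$ of compact adelic groups, and it vanishes under (a) or (b). Other types are reached from Steinberg types by a version of Carayol's lemma \cite{Ca3}. For Theorems~\ref{thmB} and~\ref{thmC}, the first cusp form is built from an Eisenstein series.

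\subsection{Organization of the paper}
Section~\ref{cohsec} contains the results on quaternion algebras. Theorems~\ref{thmA}, \ref{thmB} and~\ref{thmC} are proved in \S\ref{secA}, \S\ref{secB} and \S\ref{secC}, and the corollaries in \S\ref{seccor}.

\subsection{Notations and Conventions}
The letters $u,v,\ell$ denote finite places of $F$. We write $\cO_v$, $\varpi_v$, $\kappa_v$ and $q_v$ for the local ring of integers, a uniformizer, the residue field and its order. We write $G_v\supset I_v$ for the decomposition and inertia groups and $\frob_v$ for an arithmetic Frobenius. A character of $I_v$ that extends to $G_v$ is identified with a character of $\cO_v^\times$. A hat denotes a Teichm\"uller lift, and all $L$-functions are primitive.

Fix $\Qb\simeq\mathbb C$. Congruences are modulo the maximal ideal of $\overline\ZZ_p$. We let $\cO$ be the ring of integers of a sufficiently large finite extension of $\QQ_p$, with uniformizer $\varpi$ and residue field $\FF$.

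If $\pi$ is unramified at $v\nmid p$, then $\rho_\pi(\frob_v)$ has characteristic polynomial $X^2-a_vX+q_vs_v$, where $a_v,s_v$ are the eigenvalues of $T_v,S_v$. In parallel weight $k$ and character $\psi$, we have $s_v=\psi(v)q_v^{k-2}$. The representation $\rho_\pi$ is irreducible and compatible with the local Langlands correspondence (\cite{Ca2}, \cite{Ta}, \cite{Sk}). Inertial types always include the monodromy operator.

\section{Cohomology of Shimura curves}\label{cohsec}

Let $D$ be a quaternion algebra over $F$ which is split at $\delta\le1$ real places, with reduced norm $\nu$. Let $D^1\subset D_+^\times$ be the groups of elements of norm one and of totally positive norm, and let $D^1_f\subset D_f^\times$ be the finite adelic groups. Let $\mathcal H$ be the upper half plane. For a compact open subgroup $K=\prod_vK_v$ of $D_f^\times$, put
$$X_K=D_+^\times\backslash(\mathcal H^\delta\times D_f^\times/K),\qquad \Delta_g=(D_+^\times\cap gKg^{-1})/(F^\times\cap K).$$
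We regard $X_K$ as an orbifold. Thus, if $M$ is a $K$-module on which $F^\times\cap K$ acts trivially, then $H^i(X_K,M)=\bigoplus_gH^i(\Delta_g,M)$, with $g$ running over $D_+^\times\backslash D_f^\times/K$. The group $D_f^\times$ acts smoothly on $\tH^i=\varinjlim_KH^i(X_K,\FF)$.

If $K_v=\GL_2(\cO_v)$, put $\eta_v=\diag(1,\varpi_v)$ and $K_0(v)=K\cap\eta_vK\eta_v^{-1}$. The two pull-backs of a class $x$ from $X_K$ to $X_{K_0(v)}$ are written $x$ and $\eta_vx$. We often use that $\SL_2(\cO_v)$ is perfect when $q_v>3$.

\subsection{Ihara's lemma}
In this subsection $D$ is a division algebra and $\delta=1$.

\begin{prop}\label{ihara}
Suppose $D$ is split at $\ell$. Every element of $\tH^1$ fixed by $\SL_2(F_\ell)$ is fixed by $D_f^1$.
\end{prop}

A class $a\in H^1(X_K,\FF)$ gives, for each $g\in D_f^\times$, a homomorphism $a_g$ from $\Gamma_g=D^1\cap gKg^{-1}$ to $\FF$. For $\kappa\in K$, $y\in D_+^\times$ and $h\in D_f^\times$, we have
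\begin{equation}\label{rules}
a_{g\kappa}=a_g,\qquad a_{yg}(y\gamma y^{-1})=a_g(\gamma),\qquad (ha)_g=a_{gh}.
\end{equation}

\begin{lem}\label{dies}
The class $a$ is zero in $\tH^1$ if and only if every $a_g$ vanishes on a congruence subgroup. In that case, if $K_v=\GL_2(\cO_v)$ and $q_v>3$, then $a$ becomes zero after shrinking $K$ away from $v$ only.
\end{lem}
\begin{proof}
Necessity is clear. Suppose that every $a_g$ vanishes on a congruence subgroup, and take $v$ as in the statement. By strong approximation, $a_g$ extends continuously to $gKg^{-1}\cap D_f^1$, and the extension kills the perfect factor at $v$. Only finitely many $g$ matter. So there is an open normal subgroup $K'\subset K$, with $K'_v=K_v$, such that $a_g$ kills $D^1\cap gK'g^{-1}$ for all $g$.

By Chevalley's theorem \cite{Ch}, a subgroup of finite index in $\cO_F^\times$ contains a congruence subgroup of level prime to $v$. Hence there is $K''\subset K'$, with $K''_v=K_v$, such that every unit in $\nu(K'')$ is the square of a unit in $K'$. Each element of $D_+^\times\cap gK''g^{-1}$ is then a central unit times an element of $D^1\cap gK'g^{-1}$. So $a$ vanishes on $X_{K''}$.
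\end{proof}

We recall the reduction of Shimura curves (\cite[\S\S9--11]{Ca1} and \cite{Ja}; see \cite{DT} and \cite{Bu} for $F=\QQ$). Suppose $K=K^v\GL_2(\cO_v)$ with $K^v$ sufficiently small. The canonical models of $X_K$ and $X_{K_0(v)}$ extend to proper schemes over $\cO_v$, compatibly with the degeneracy maps and with the actions of the centre and of the adeles away from $v$. Their geometric special fibres have the following properties.
\begin{enumerate}
\item[(G1)] $\overline X_K$ is smooth.
\item[(G2)] $\overline X_{K_0(v)}$ consists of two copies of $\overline X_K$ crossing at the supersingular points. On each copy, each degeneracy map is the identity or the $q_v$-Frobenius, composed with a power of the central element $\varpi_v$.
\item[(G3)] The supersingular set meets every connected component. It is identified, equivariantly away from $v$, with $B^\times\backslash B_f^\times/K^v\cO_{B_v}^\times$. Here $B$ is totally definite, ramified at $v$, and isomorphic to $D$ at the other finite places.
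\end{enumerate}

\begin{lem}\label{spread}
Let $a\in\tH^1$ be fixed by $\SL_2(F_\ell)$. There are a representative $a\in H^1(X_K,\FF)$ and a finite Galois extension $F'/F$ such that, for almost all $v$ split completely in $F'$,
\begin{equation}\label{inv}
a_{gh}=a_g\ \text{ on }\ \Gamma_g\cap\Gamma_{gh}\qquad\text{for all }g\in D_f^\times,\ h\in\GL_2(F_v).
\end{equation}
\end{lem}
\begin{proof}
Represent $a$ on some $X_{K^*}$ whose groups $\Delta_g$ are torsion-free. The local factors of $K^*\cap D_f^1$ are topologically finitely generated, and almost all are perfect. So this group has only finitely many continuous homomorphisms to $\FF$. Choose $K\subset K^*$ such that all of them kill $K\cap D_f^1$.

Choose $F'$ such that $G_{F'}$ acts trivially on $H^1_{\text{\'et}}(X_{K^*,\overline F},\FF)$, and such that $\varpi_v\in F^\times K^*$ for almost all $v$ split in $F'$. The latter holds once $F'$ contains a suitable ray class field. Let $v\nmid p\ell$ be such a place, with $q_v>3$ and $K_v=K^*_v=\GL_2(\cO_v)$.

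Work in the direct limit over subgroups of $K^*$ obtained by shrinking away from $v$. By Lemma~\ref{dies}, $a$ is already fixed by $\SL_2(F_\ell)$ in this limit. By (G1), we may regard $a$ as a class on the special fibre. Form $\bar b=a-\eta_va$ on the special fibre with Iwahori level at $v$. As $a$ is fixed by Frobenius and by $\varpi_v$, (G2) shows that $\bar b$ vanishes on both copies.

By the Mayer--Vietoris sequence, $\bar b$ therefore lies in the subspace $W/W_0$, where $W$ is the space of smooth $\FF$-valued functions on the supersingular set and $W_0$ consists of those constant on each connected component of the curve. By (G3) and strong approximation for $B$, the functions in $W$ fixed by $\SL_2(F_\ell)$ are those factoring through the reduced norm. They include $W_0$, and at each finite level the two spaces have the same dimension. So $W_0=W^{\SL_2(F_\ell)}$.

Let $w\in W$ represent $\bar b$. Since $\bar b$ is fixed by $\SL_2(F_\ell)$, the map $s\mapsto sw-w$ is a homomorphism $\SL_2(F_\ell)\to W_0$. It is zero, because $\SL_2(F_\ell)$ is perfect. Thus $w\in W_0$ and $\bar b=0$.

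Applying the specialization map, we see that $b=a-\eta_va\in H^1(X_{K^*_0(v)},\FF)$ vanishes after shrinking the level away from $v$. By strong approximation, each $b_g$ then comes from a continuous homomorphism $K^*\cap D_f^1\to\FF$. By the choice of $K$, this proves \eqref{inv} at level $K$ for $h=\eta_v$. It also holds for $h\in F_v^\times K_v$, by \eqref{rules} and the choice of $v$. The general case follows, since an element fixing two vertices of the tree of $\GL_2(F_v)$ fixes the path between them.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ihara}]
Take $a$, $K$ and $F'$ as in Lemma~\ref{spread}, and let $T$ be the set of places split in $F'$ for which \eqref{inv} holds. Fix $g\in D_f^\times$. Let $\gamma\in\Gamma_g$ generate a quadratic field $E=F(\gamma)$ which does not embed in $F'$ over $F$. We claim that
\begin{equation}\label{torus}
a_{xg}(\gamma)=a_g(\gamma)\quad\text{for every finite idele $x$ of $E$ of norm one.}
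\end{equation}

The function $\varphi(x)=a_{xg}(\gamma)$ is defined on all finite ideles of $E$, because they commute with $\gamma$. By \eqref{rules}, it is invariant under the totally positive elements of $E^\times$ and under an open subgroup. By \eqref{inv}, it is invariant under $E_v^\times$ for $v\in T$. So it factors through $\mathrm{Gal}(E'/E)$ for a finite abelian extension $E'/E$ in which all places above $T$ split. The Chebotarev density theorem gives $E'\subset EF'$. Since $E\cap F'=F$, we have $E'=EF''$ with $F''/F$ abelian. The Artin symbol of $x$ in $E'/E$ is thus determined by the norm of $x$, and \eqref{torus} follows.

Now let $u$ be any finite place and $h\in D_u^1$. Choose a two-dimensional commutative subalgebra of $D_u$ containing $ghg^{-1}$. It contains a non-central element $\gamma_u$ of norm one so close to $1$ that it lies in $gKg^{-1}\cap ghK(gh)^{-1}$. Write $ghg^{-1}=s+t\gamma_u$ with $s,t\in F_u$. Pick $u'\in T$ with $u'\neq u$.

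Consider the $\gamma\in\Gamma_g\cap\Gamma_{gh}$ which are close to $\gamma_u$ in $D_u$ and generate a quadratic field over $F_{u'}$. These are non-empty open local conditions. By strong approximation, such $\gamma$ include a whole coset of a congruence subgroup. For each of them $u'$ does not split in $F(\gamma)$, so \eqref{torus} applies. The element
$$x=(s+t\gamma)\big/\sqrt{\nu(s+t\gamma)}\in F_u[\gamma],$$
with the square root taken near $1$, has norm one and is close to $ghg^{-1}$. So $xg\in ghK$, and $a_{gh}(\gamma)=a_{xg}(\gamma)=a_g(\gamma)$.

The homomorphism $a_{gh}-a_g$ vanishes on a coset of a congruence subgroup, hence on that subgroup. This holds for all $g$, so $ha=a$ in $\tH^1$ by Lemma~\ref{dies}. The stabilizer of $a$ is open and contains every $D_u^1$, so it contains $D_f^1$.
\end{proof}

\subsection{Local types}\label{localsec}
The following lemma is a case of Carayol's classification \cite{Ca3}.

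\begin{lem}\label{local}
For $v\nmid p$, the possible components $\tau_v$ of a type are as follows.
\begin{enumerate}
\item[(P)] $\tau_v=\mu_1\oplus\mu_2$, where $\mu_i$ is a character of $\cO_v^\times$ lifting $\chibar_i|_{I_v}$.
\item[(D)] $v\in\cP$ and $\tau_v=\widehat\chi_2\otimes\tau(\theta)$, where $\theta$ is a character of $\FF_{q_v^2}^\times$ of $p$-power order, viewed as a tame character of $I_v$. If $\theta\ne\theta^{q_v}$, then $\tau(\theta)=\theta\oplus\theta^{q_v}$. Otherwise $\tau(\theta)$ is $\theta$ times a non-trivial unipotent representation, and we call $\tau_v$ special.
\end{enumerate}
\end{lem}
\begin{proof}
The Frobenius semi-simple Weil--Deligne representation of a local lift $\rho_v$ is a sum of two characters, special, or irreducible. The first two cases give (P) and the special case of (D).

Suppose it is irreducible. The kernel $I'$ of $I_v\to\ZZ_p$ has order prime to $p$, so it acts by $\widehat\chi_1\oplus\widehat\chi_2$. These characters agree on $I'$, as otherwise their eigenlines would be stable under $G_v$. Hence $\rho_v\otimes\widehat\chi_2^{-1}$ is trivial on $I'$. It is therefore induced from the unramified quadratic extension, and inertia acts by $\theta\oplus\theta^{q_v}$ with $\theta\neq\theta^{q_v}$ of $p$-power order. This forces $p\mid q_v+1$ and $\chibar(\frob_v)=-1$, so $v\in\cP$. Conversely, the same three constructions realize each $\tau_v$ listed.
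\end{proof}

To a local component $\pi_v$ of a lift, at any finite place, we attach an \emph{exact triple} $(D_v,K_v,\lambda_v)$.
\begin{itemize}
\item If $\pi_v$ is a principal series with inertial characters $\mu_1,\mu_2$, let $c$ be the conductor exponent of $\mu_1/\mu_2$. Take $D_v$ split, $K_v\subset\GL_2(\cO_v)$ the matrices that are upper triangular modulo $\varpi_v^c$, and $\lambda_v(g)=(\mu_1/\mu_2)(g_{22})\,\mu_2(\det g)$. The first factor is omitted when $c=0$.
\item If $\pi_v$ is a discrete series, take $D_v$ non-split, $K_v=\cO_{D_v}^\times$, and $\lambda_v$ an irreducible $K_v$-constituent of the Jacquet--Langlands transfer of $\pi_v$. In case (D) we take $\lambda_v=\theta\cdot(\widehat\chi_2\circ\nu)$.
\end{itemize}

We say that a generic representation of $\GL_2(F_v)$ \emph{contains} $\lambda_v$ if it transfers to $D_v^\times$ and the transfer contains $\lambda_v$. This happens exactly when it has the inertial type of $\pi_v$. In the first case this is newvector theory, applied after twisting by $\mu_2^{-1}$. In the second it is Clifford theory for $D_v^\times/K_v\simeq\ZZ$.

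If $\mu_1=\mu_2$, taking $c=1$ instead gives the \emph{relaxed triple}. The representations containing its character are the twists by an extension of $\mu_1$ of an unramified representation or of the Steinberg representation. If $v\nmid p$ and $v\notin\cP$, the latter is never a component of a lift.

For $v\nmid p$, each $\lambda_v$ is a character. Its restriction to the central $\cO_v^\times$ is $\det\tau_v$, and its reduction depends only on $\rhob_0$ and $(D_v,K_v)$.

\subsection{Hecke modules}\label{heckesec}
Let $\pi$ be a lift satisfying (a) or (b) of Theorem~\ref{thmA}. For a lift $\pi'$, write $\pi'\sim\pi$ if it has the weight of $\pi$, its inertial types above $p$, and, when $\pi$ is ordinary, $a_v(\pi')\equiv a_v(\pi)$ for $v\mid p$. Then $\pi'$ also satisfies (a) or (b), and $\varepsilon_{\pi'}=\varepsilon_\pi$.

At each $v\nmid p$ choose the exact or relaxed triple of $\pi_v$, almost always the exact one. At $v\mid p$ choose the relaxed triple if $\pi$ is ordinary, and the exact one otherwise. There is a quaternion algebra $D$ with these finite components and $\delta\le1$. Put $K=\prod K_v$; it contains $\cO_F^\times$.

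\begin{lem}\label{neat}
After relaxing the triple at finitely many places $u\notin\cP$, which can be chosen outside any given finite set, no $\Delta_g$ has an element of order $p$.
\end{lem}
\begin{proof}
The characteristic polynomial of an element of an Iwahori subgroup at $u$ splits modulo $u$. Suppose that $\gamma$ has order $p$ in $\Delta_g$.

If $p$ is odd, then $\gamma^2/\nu(\gamma)\in gKg^{-1}$ has order $p$ and norm one, so $[F(\zeta_p):F]=2$. Thus we are in case (a) and $\omega_p$ is quadratic. As $\chibar\ne\omega_p$, there are infinitely many $u$ with $q_u\equiv-1$ and $\chibar(\frob_u)\neq-1$. Relaxing at one such $u$ excludes every such $\gamma$.

If $p=2$, then $\chibar$ is non-trivial of odd order, and $\gamma^2$ is a totally negative unit $\epsilon$. For each of the finitely many classes of such $\epsilon$ modulo squares, relax at an odd place $u$ inert in $F(\sqrt\epsilon)$ with $\chibar(\frob_u)\neq1$.
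\end{proof}

We assume from now on that this has been done. It does not change the set of lifts containing all the $\lambda_v$, and it makes Poincar\'e duality available on $X_K$ with coefficients over $\cO$ or $\FF$.

Let $V$ be the algebraic representation giving the weight of $\pi$, on which $K$ acts through its components above $p$. Let $L$ be a $K$-stable $\cO$-lattice in $V\otimes\bigotimes_v\lambda_v^\vee$, and put $\bar L=L/\varpi L$. The group $\cO_F^\times$ acts trivially on $L$, because the central character of $\pi$ is trivial on it. In the ordinary case take the lattice $\bigotimes_{F\hookrightarrow\Qb}\mathrm{Sym}^{k-2}\cO^2$, on which all integral matrices above $p$ act.

Let $\TT$ be the polynomial $\cO$-algebra on the $T_u,S_u$ for $u$ outside a sufficiently large finite set. In the ordinary case adjoin $U_v=[K\diag(\varpi_v,1)K]$ for $v\mid p$. Let $\fm\subset\TT$ be the maximal ideal given by $\pi$ and, in the ordinary case, its unit roots. On cohomology with coefficients in the dual lattice $L^\vee$, let $[KgK]\in\TT$ act as $[Kg^{-1}K]$, where $g^{-1}$ acts on $L^\vee$ as the transpose of $g$. Duality is then $\TT$-equivariant.

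Call a smooth $\FF$-representation of $D_f^\times$ \emph{abelian} if $D_f^1$ acts trivially on it.

\begin{lem}\label{vanish}
If $A$ is abelian and $M$ is $\bar L$ or $\bar L^\vee$, then $H^i(K,A\otimes M)_\fm=0$ for $i=0,1$.
\end{lem}
\begin{proof}
Assume (a). Choose $u\notin\cP$ with $T_u\in\TT$ and $q_u>3$. The group $\SL_2(\cO_u)$ is perfect and acts trivially, so every class of degree at most $1$ is inflated from $K/\SL_2(\cO_u)$. Conjugation by $\eta_u$ does not change determinants. Hence $T_u=(q_u+1)z$ and $S_u=z^2$, where $z$ is the action of $\eta_u^{\pm1}$ on $A$. So $T_u^2-(q_u+1)^2S_u$ acts as zero. This element is not in $\fm$, as $u\notin\cP$.

Assume (b). The computation is that of ordinary parts (compare \cite{Em}). Take first $M=\bar L$, and put $M'=A\otimes M$. Let $t=\diag(p,1)$ at the places above $p$. The operator $U=[KtK]$ is a product of powers of the $U_v$, so $U\notin\fm$. It suffices to show that each class is killed by a power of $U$.

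Let $J\subset K$ consist of the elements which are upper triangular above $p$, and let $N\simeq\ZZ_p^d$ be the upper unipotent subgroup above $p$. Let $Z$ be the group of $\diag(z,z^{-1})$ above $p$ with $z\in\mu_{p-1}(\ZZ_p)$. On the cohomology of $J$ and $N$, define $U$ as the action of $t$ followed by corestriction. The restriction maps commute with $U$, since $N$ is transitive on $K/(K\cap tKt^{-1})$.

The operator $U^n$ factors through restriction to $K\cap t^{-n}Kt^n$, and these groups decrease to $J$. So a class vanishing on $J$ is killed by a power of $U$. In the exact sequence
$$0\to H^1(J/N,M'^N)\to H^1(J,M')\to H^1(N,M')^Z,$$
$U$ acts on the first term through its action on $M'^N$. It remains to show that $U$ is nilpotent on $H^0(N,M')$ and on $H^1(N,M')^Z$.

Filter $\bar L$, compatibly with $N$, $Z$ and $t$, so that the graded pieces are spanned by monomials in the standard basis $e_1,e_2$. We may replace $M$ by one piece, on which $N$ acts trivially. Corestriction from $pN$ to $N$ is then multiplication by $p^d$ on $H^0$, hence zero. On $H^1$ it sends $f$ to $x\mapsto p^{d-1}f(px)$, which is zero if $d>1$. If $d=1$, then $t$ kills every piece except that of $e_2^{k-2}$. For this piece $Z$ acts on $H^1(N,M')$ by $z^{-2}z^{2-k}=z^{-k}$. There are no invariants, since $(p-1)\nmid k$.

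For $M=\bar L^\vee$ use $t^{-1}$ and the lower triangular elements of $K$. The last character becomes $z^k$, and nothing else changes.
\end{proof}

If $\delta=1$, then $\tH^0$ is abelian by strong approximation. Lemma~\ref{vanish} and duality then show that the localized cohomology of $\bar L$ and $\bar L^\vee$, with or without compact support, is concentrated in degree $1$. So in all cases
\begin{equation}\label{free}
H^\delta(X_K,L)_\fm\ \text{ is $\cO$-free, with reduction }\ H^\delta(X_K,\bar L)_\fm .
\end{equation}
The same holds for $L^\vee$ and for $H_c^\delta$, and $H_c^\delta(X_K,L)_\fm$ is the $\cO$-dual of $H^\delta(X_K,L^\vee)_\fm$.

Let $C_c(K,L)$ be the image of $H^\delta_c(X_K,L)_\fm$ in $H^\delta(X_K,L)_\fm$, and let $C(K,L)$ be its saturation. Then $C_c(K,L)$ is the $\cO$-dual of $C(K,L^\vee)$. Unless $D=M_2(\QQ)$, both $C_c$ and $C$ are all of $H^\delta_\fm$.

By the Eichler--Shimura isomorphism and the Jacquet--Langlands correspondence,
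\begin{equation}\label{ES}
C(K,L)\otimes\Qb\simeq\bigoplus_{\pi'}\mathrm{Hom}_K\Big(\bigotimes_v\lambda_v,\ \pi'^D_f\Big)_\fm^{\oplus2^\delta}.
\end{equation}
Here $\pi'$ runs over the cuspidal representations of the weight of $\pi$ having a transfer $\pi'^D$, and the subscript selects the eigensystems reducing to $\fm$. When $\delta=0$, one-dimensional automorphic representations do not contribute, by Lemma~\ref{vanish} with $i=0$.

The representation $\pi$ contributes to \eqref{ES}, and every contributing $\pi'$ is a lift with $\pi'\sim\pi$. In the ordinary case this uses $k>2$: on an unramified twist of Steinberg, $U_v^2$ is $q_v^{k-2}$ times a unit, so $\pi'_v$ must be unramified for $v\mid p$.

\subsection{Increasing the ramification}
We continue to assume that $\pi$ satisfies (a) or (b).

\begin{prop}\label{carayol}
Choose triples for $\pi$ as in \S\ref{heckesec}. For $v\nmid p$, let $\lambda'_v\equiv\lambda_v$ be a character of $K_v$ of finite order, equal to $\lambda_v$ for almost all $v$. Suppose that $\xi=\prod_v\lambda_v/\lambda'_v$ is trivial on $\cO_F^\times$. Then some lift $\pi'\sim\pi$ contains $\lambda'_v$ for every $v\nmid p$.
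\end{prop}
\begin{proof}
Put $L'=L\otimes\xi$, so that $\bar L'=\bar L$. Then \eqref{free} and \eqref{ES} hold for $L'$ too, and it suffices to show that $C(K,L')$ and $C(K,L)$ have the same rank. This follows from \eqref{free} unless $D=M_2(\QQ)$.

In that case let $\partial_K$ be the Borel--Serre boundary of $X_K$. The rank of $C(K,L)$ is
$$\dim H^1_c(X_K,\bar L)_\fm-\mathrm{rank}\,H^0(\partial_K,L)_\fm .$$
The character $\xi$ has $p$-power order and is trivial above $p$, so it kills unipotent elements. It also kills $-1$, and hence the stabilizers of the cusps. So the reductions of $H^0(\partial_K,L)$ and $H^0(\partial_K,L')$ are the same $\TT$-submodule of $H^0(\partial_K,\bar L)$, and the ranks agree.
\end{proof}

\begin{prop}\label{raise}
Suppose $\ell\in\cP$ and the type of $\pi$ at $\ell$ is scalar. Then some lift $\pi'\sim\pi$ is special at $\ell$ and has the type of $\pi$ at all other places.
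\end{prop}
\begin{proof}
Use exact triples away from $p$, apart from the places of Lemma~\ref{neat}, and omit $\ell$ from $\TT$. We have $K_\ell=\GL_2(\cO_\ell)$ and $\lambda_\ell=\mu\circ\det$. Extend $\mu$ by $\mu(\varpi_\ell)=1$, so that $\GL_2(F_\ell)$ acts on $L$. Put $K_0=K_0(\ell)$ and $\alpha(x,y)=x+\eta_\ell y$. We claim that, for $M=\bar L$ and $M=\bar L^\vee$,
\begin{equation}\label{inj}
\alpha:H^\delta(X_K,M)_\fm^2\to H^\delta(X_{K_0},M)_\fm\quad\text{is injective.}
\end{equation}

Suppose $\alpha(x,y)=0$, and let $A=(\tH^\delta)^{D_f^1}$. The image of $x$ in $\tH^\delta\otimes M$ is fixed by $\SL_2(\cO_\ell)$ and its conjugate by $\eta_\ell$, hence by $\SL_2(F_\ell)$. We check that it lies in $A\otimes M$. If $\delta=0$, this is strong approximation. If $\delta=1$ and $D$ is a division algebra, it is Proposition~\ref{ihara}.

If $D=M_2(\QQ)$, we use the classical argument \cite{Ri2}. Pass to a sufficiently divisible principal level $n$ prime to $\ell$. On each component, $x$ and $-\eta_\ell y$ are homomorphisms on $\Gamma(n)$ and a conjugate of it, and they agree on the intersection. They extend to the amalgam, which has finite index in $\SL_2(\ZZ[1/\ell])$. Every subgroup of finite index in $\SL_2(\ZZ[1/\ell])$ is a congruence subgroup \cite{Se}, so the image of $x$ is zero.

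Thus $x$ maps into $H^0(K,A\otimes M)_\fm$, which is zero by Lemma~\ref{vanish}. If $\delta=0$, this gives $x=0$. If $\delta=1$, the Hochschild--Serre sequence embeds the kernel of $H^1(X_K,M)\to\tH^1\otimes M$ in $H^1(K,\tH^0\otimes M)$, compatibly with $\TT$. So again $x=0$ by Lemma~\ref{vanish}. By symmetry $y=0$, which proves \eqref{inj}.

Suppose that the required $\pi'$ does not exist. By \eqref{ES}, the rank of $C(K_0,L)$ is then twice that of $C(K,L)$, and by duality the same is true for $L^\vee$. By \eqref{free} and \eqref{inj}, the map $\alpha:C(K,L)^2\to C(K_0,L)$ is an isomorphism, and so is its analogue for $L^\vee$. The transpose of the latter is the pair of trace maps $\beta$. So $\beta:C_c(K_0,L)\to C_c(K,L)^2$ is an isomorphism.

We deduce that $\beta:C(K_0,L)\to C(K,L)^2$ is an isomorphism. Only $D=M_2(\QQ)$ needs an argument. There $C(K,L)/C_c(K,L)$ is the torsion of $H^1(\partial_K,L)_\fm$, as the localized $H_c^2$ vanishes. The Borel subgroup of $\GL_2(\QQ_\ell)$ has two orbits on the oriented edges of the tree, and each maps bijectively to the vertices under one of the two endpoint maps. So $\partial_{K_0}$ is the disjoint union of two copies of $\partial_K$, compatibly with $L$ and $\TT$. Hence
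$$[C(K_0,L):C_c(K_0,L)]=[C(K,L):C_c(K,L)]^2,$$
which gives the assertion.

It follows that $\beta\alpha$ is an automorphism of $C(K,L)^2$. Its matrix has diagonal entries $q_\ell+1$ and off-diagonal entries $T_\ell$ and $S_\ell^{-1}T_\ell$. So $T_\ell^2-(q_\ell+1)^2S_\ell$ is invertible on $C(K,L)$. Its eigenvalue on $\pi$ is $(x_1-q_\ell x_2)(x_1-q_\ell^{-1}x_2)$, where $x_1,x_2$ are the Frobenius eigenvalues of $\rho_\pi|_{G_\ell}\otimes\mu^{-1}$. This is not a unit, since $\ell\in\cP$, and we have a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thmA}}\label{secA}

\emph{Step 1. There is a lift $\pi_1\sim\pi$, with $\Sigma(\pi_1)\subset\Sigma(\pi)$, whose type is scalar or special at every place of $\cP$.}

Use the exact triples of $\pi$ away from $p$. For $v\in\Sigma(\pi)$, the group $K_v$ is an Iwahori subgroup or $\cO_{D_v}^\times$, and $\lambda_v\equiv\widehat\chi_2\circ\nu$. A representation containing a character of $K_v$ that factors through $\nu$ has scalar or special type. So we only have to replace these $\lambda_v$ by such characters.

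If $p$ is odd, write $\lambda_v|_{\cO_v^\times}=\widehat\chi_2^2\xi_v^2$ with $\xi_v$ of $p$-power order, and put $\lambda'_v=(\widehat\chi_2\xi_v)\circ\nu$. Then $\lambda'_v=\lambda_v$ on the centre, and Proposition~\ref{carayol} gives $\pi_1$.

If $p=2$, put $\lambda'_v=\widehat\chi_2\circ\nu$. The product $\epsilon$ of the $\lambda_v/\lambda'_v$ on $\cO_F^\times$ has some order $2^n$, and we cancel it at auxiliary places. Let $F'$ be obtained by adjoining all $2^{n+1}$-th roots of all units to $F$. It is a finite Galois $2$-extension, while $\chibar$ is non-trivial of odd order. So each conjugacy class of $\mathrm{Gal}(F'/F)$ is the Frobenius class of an odd place $u\notin\cP$ at which $\pi$ is unramified. Choose one $u$ for each class.

If a unit $x$ is $1$ modulo all these $u$, then every element of $\mathrm{Gal}(F'/F)$ fixes a $2^{n+1}$-th root of $x$. So $x$ is a $2^{n+1}$-th power at almost all places. By the Grunwald--Wang theorem it is a $2^n$-th power in $F$, and $\epsilon(x)=1$. Hence $\epsilon$ is the restriction of a character $\prod_u\xi_u$ of $\prod_u\kappa_u^\times$, which we may take of $2$-power order. Relax the triples at these $u$ and put $\lambda'_u(g)=\xi_u(g_{22})$. Now Proposition~\ref{carayol} gives $\pi_1$.

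\emph{Step 2. There is a lift $\pi_2\sim\pi$, with $\Sigma(\pi_2)=\Sigma(\tau)$, which is special at every place of $\Sigma(\tau)$.}

Apply Proposition~\ref{raise} at each place of $\Sigma(\tau)\setminus\Sigma(\pi_1)$ in turn.

\emph{Step 3. There is a lift $\pi'\sim\pi$ of type $\tau$.}

For each $v\nmid p$ we choose a triple $(D_v,K_v,\lambda_v)$ for $\pi_2$ and a triple $(D_v,K_v,\lambda'_v)$ for $\tau_v$, with the same $D_v$ and $K_v$.
\begin{itemize}
\item If $\tau_v$ is in case (D), then $\pi_2$ is special at $v$. Use both exact triples.
\item If $v\in\Sigma(\tau)$ and $\tau_v$ is in case (P), use the exact triple of $\tau_v$, whose group is the Iwahori subgroup. The special representation $\pi_{2,v}$ contains the character $\lambda_v=\mu\circ\det$ of this group, where $\mu$ is its inertial character. Use this relaxed triple for $\pi_2$. The construction of \S\ref{heckesec} and Proposition~\ref{carayol} apply to it unchanged, as they only require that $\pi_{2,v}$ contain $\lambda_v$.
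\item If $v\notin\Sigma(\tau)$, then both types are in case (P). If $\chibar$ is ramified at $v$, both have the exponent $c$ of $\widehat\chi$, since characters of $\cO_v^\times$ of $p$-power order are tame. If both types are scalar, both have $c=0$. In these two situations use the exact triples. Otherwise $\chibar$ is unramified at $v$ and $v\notin\cP$, and we take $c=1$ for both.
\end{itemize}
In every case $\lambda'_v\equiv\lambda_v$, and by \S\ref{localsec} a lift containing $\lambda'_v$ has type $\tau_v$ at $v$. On $\cO_F^\times$ we have $\prod_v\lambda_v/\lambda'_v=\varepsilon_{\pi_2}/\varepsilon_\tau=1$. Proposition~\ref{carayol} gives $\pi'$. \qed

\section{Proof of Theorem~\ref{thmB}}\label{secB}

Theorems~\ref{thmB} and~\ref{thmC} are unaffected by twisting by $\widehat\chi_2^{-1}$, so we assume $\chibar_2=1$. We first recall three facts, in a generality that also covers \S\ref{secC}. Let $\chibar\ne\omega_p^{-1}$, and let $k>2$, with $k$ even if $p=2$. Let $\psi$ be the Teichm\"uller lift of $\chibar\omega_p^{1-k}$, and let $\fc$ be its conductor. No prime dividing $\fc$ lies in $\cP$.

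We use the normalized Fourier coefficients $c(\fa,f)$ and constant terms $c_{\mathcal A}(f)$ at cusps $\mathcal A$ of \cite[\S2]{DK1}. Normalized expansions and constant terms are multiplicative in $f$. The form $f|\mathfrak b$ is defined by $c(\fa,f|\mathfrak b)=c(\fa\mathfrak b^{-1},f)$.

\begin{enumerate}
\item[(E1)] (Deligne--Ribet \cite{DR}.) As $\chibar\omega_p\neq1$, the number $\mathcal L=2^{-d}L(1-k,\psi)$ is $p$-integral. For odd $p$, so is $L(0,\widehat\chi)$, and
$$L(1-k,\psi)\equiv L(0,\widehat\chi)\prod_{v\mid p}(1-\widehat\chi(v)).$$
\item[(E2)] (\cite[\S4]{DK1}, \cite[\S3]{FR2}.) There is an Eisenstein eigenform $E_0$ of weight $k$, level $\fc$ and character $\psi$, with $c(\fa,E_0)=\sum_{\mathfrak b\mid\fa}\psi(\mathfrak b)\mathrm N\mathfrak b^{k-1}$. Each constant term of $E_0$ is zero or a root of unity times $\mathcal L$. For $\ell\nmid\fc$, each constant term of $E_0-E_0|\ell$ is zero or a root of unity times $\mathcal L\,(1-\psi(\ell)^{-1}q_\ell^{-k})$.
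\item[(E3)] (\cite[\S10.3]{Si}; see also \cite[\S8.2]{DK2}.) There is a form $H$ of level $1$, trivial character and some weight $w>0$, whose $q$-expansion and whose constant terms at all cusps are congruent to $1$.
\end{enumerate}

Replacing $H$ by a power, we assume that $w$ is divisible by $2(p-1)$ and by the order of $\psi$. Let $E$ be $E_0$, or $E_0-E_0|\ell$ with $\ell\nmid p\fc$. Let $h$ be the number of cusps of its level, and put
$$P(Y)=\prod_{\mathcal A}\big(Y-c_{\mathcal A}(E)^w/c_{\mathcal A}(H)^k\big)\in\cO[Y].$$
Choose a power $r$ of $|\FF|$ with $r\ge wh$ and $w\mid r(r-1)$. Then $\psi^r=\psi$ and $E^r\equiv E|(r)$. For every monic multiple $Q\in\cO[Y]$ of $P$, the form
\begin{equation}\label{fQ}
f_Q=E^{r-wh}\,H^{k\deg Q}\,Q(E^w/H^k)
\end{equation}
is a polynomial in $E$ and $H$ and vanishes at every cusp. So it is a cusp form with coefficients in $\cO$, character $\psi$ and the level of $E$. Moreover $f_Q\equiv E^{r-wh}Q(E^w)$.

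We now assume the hypotheses of Theorem~\ref{thmB}, so that $\fc$ is prime to $p$.

\smallskip
$(2)\Rightarrow(1)$. If $\mathcal L\equiv0$, take $E=E_0$. Otherwise take $E=E_0-E_0|\ell$, where $\ell\in\Sigma(\tau)$ satisfies $\psi(\ell)q_\ell^k\equiv1$. By (E2), $P\equiv Y^h$. So $f_P$ has weight $kr\equiv k\pmod{p-1}$, and $f_P\equiv E|(r)$.

For $v\mid p$ we have $c(\fa,T_vf)\equiv c(v\fa,f)$. Applying a product of these operators to $f_P$ therefore gives a cusp form congruent to $E$. By the Deligne--Serre lemma \cite[Lemme 6.11]{DS}, there is a cuspidal eigenform of weight $kr$, character $\psi$ and the level of $E$, with $a_v\equiv1+\psi(v)q_v^{k-1}$ for all $v$ prime to the level. In particular $a_v\equiv1$ for $v\mid p$.

By Hida theory (\cite[\S3]{Hi}, \cite[\S1]{Wi1}), its ordinary stabilization lies in a cuspidal family of the same tame level. As $k\equiv kr\pmod{p-1}$, this family has a classical member of weight $k$, character $\psi$ and Iwahori level above $p$, with congruent eigenvalues. That member is old above $p$, because $k>2$.

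We obtain a lift $\pi$, ordinary of weight $k$, with $a_v(\pi)\equiv1$ for $v\mid p$. Its level divides that of $E$, so $\Sigma(\pi)\subset\Sigma(\tau)$. Its type is balanced, so $\varepsilon_\pi=\varepsilon_\tau$. If $\chibar\neq\omega_p$, then (a) of Theorem~\ref{thmA} holds. If $\chibar=\omega_p$, then $\omega_p^2\ne1$, and for $F=\QQ$ we have $k\equiv2\pmod{p-1}$; so (b) holds. Theorem~\ref{thmA} now gives (1).

\smallskip
For the other two implications, note that for $v\nmid p$,
\begin{equation}\label{unr}
H^1(I_v,\chibar^{-1})^{G_v}=0\quad\text{unless}\quad\chibar|_{G_v}=\omega_p^{-1}|_{G_v}.
\end{equation}

$(1)\Rightarrow(3)$. Suppose $\chibar|_{G_v}\neq1$ for all $v\mid p$. By Ribet's lemma \cite[Proposition 2.1]{Ri1}, $\rho_\pi$ has a lattice whose reduction is a non-split extension with subrepresentation $\chibar_2$ and quotient $\chibar_1$. Let $0\neq c\in H^1(G_F,\chibar^{-1})$ be its class.

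For $v\mid p$, the representation $\rho_\pi|_{G_v}$ has an unramified one-dimensional quotient on which $\frob_v$ acts by the unit root \cite[Theorem 2]{Wi1}. The corresponding stable line reduces to a line with character $\chibar_1$, which splits the extension on $G_v$. For $v\nmid p$ outside $\cP$, the class $c$ is unramified by \eqref{unr}. For $v\in\cP\setminus\Sigma(\tau)$, it is unramified because inertia acts by scalars. So $c\in\Sel_{\Sigma(\tau)}$.

\smallskip
$(3)\Rightarrow(2)$. If $\chibar|_{G_v}=1$ for some $v\mid p$, then $L(1-k,\psi)\equiv0$ by (E1). If $\chibar|_{G_v}=\omega_p^{-1}|_{G_v}$ for some $v\in\Sigma(\tau)$, then $\psi(v)q_v^k\equiv1$. In both cases (2) holds.

In the remaining case, \eqref{unr} shows that a non-zero class in $\Sel_{\Sigma(\tau)}$ is unramified everywhere. So the $\widehat\chi^{-1}$-part of the $p$-class group of the field cut out by $\chibar$ is non-zero. Now $p$ is odd, $\chibar^{-1}\neq\omega_p$, and $\chibar$ is totally odd and non-trivial on every $G_v$ with $v\mid p$. Under these conditions Wiles \cite[Theorem 3]{Wi2} proved that this part has the same order as $\ZZ_p[\widehat\chi]/(L(0,\widehat\chi))$. Hence $L(0,\widehat\chi)\equiv0$, and (2) follows from (E1). \qed

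\section{Proof of Theorem~\ref{thmC}}\label{secC}

Use the construction \eqref{fQ} with $k=4$ and $E=E_0$. Each non-zero root of $P$ modulo $\varpi$ is a $w$-th power in $\FF^\times$, so it is a root of $Y^{r(r-1)/w}-1$. The roots of this polynomial have multiplicity at least $r/w\ge h$. Hence $P$ has a monic multiple $Q\equiv Y^h(Y^{r(r-1)/w}-1)$. The cusp form $f_Q$ has weight $4r^2\equiv4\pmod{p-1}$, and
$$f_Q\equiv E^{r^2}-E^r\equiv E|(r^2)-E|(r).$$

This is non-zero modulo $\varpi$, since its coefficient at $(r)$ is $-1$. For $v\nmid p\fc$ it is an eigenvector of $T_v$ modulo $\varpi$, with eigenvalue $1+\chibar(\frob_v)$. The Deligne--Serre lemma gives a lift $\pi$ of parallel weight $4r^2$, character $\psi$ and level dividing $\fc$. Its type is balanced and $\Sigma(\pi)=\emptyset$. By Theorem~\ref{thmA}(a), every balanced type occurs in weight $4r^2$. \qed

\section{Proofs of Corollaries}\label{seccor}

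\begin{proof}[Proof of Corollary~\ref{corA}]
Define a type $\tau$ as follows. For $v\notin S\cap\cP$, let $\tau_v=\widehat\chi_1\oplus\widehat\chi_2$. For $v=v_i$ with $e_i=2$, let $\tau_v=\theta\oplus\theta^{-1}$, where $\theta$ is a character of $I_v$ of order $p$. This is case (P) if $q_v\equiv1$ and case (D) if $q_v\equiv-1$, and its conductor exponent is $2$. At the other places of $S\cap\cP$, take the special type $\widehat\chi_2\otimes\tau(1)$. Its conductor exponent is $1$ if $\chibar_2$ is unramified at $v$, and that of $\rhob_0$ otherwise.

The conductor of $\tau$ thus has the required form. Each $\det\tau_v$ has order prime to $p$, so $\tau$ is balanced. Finally $\Sigma(\tau)=S\cap\cP$, and $\Sel_{S\cap\cP}=\Sel_S\ne0$ by \eqref{unr}. Theorem~\ref{thmB} gives the lift.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
Put $\chibar_1=\bar\psi_1\omega_p^{k-1}$ and $\chibar_2=\bar\psi_2$. The character $\omega_p^k$ is ramified above $p$, so $\chibar\neq\omega_p^{-1}$ and Theorem~\ref{thmB} applies. Condition (i) says that every $v\mid\fn$ lies in $\cP$. No prime dividing $\fc_1\fc_2$ lies in $\cP$.

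Assume (i) and (ii). Let $\tau_v=\tau(1)$ for $v\mid\fn$ and $\tau_v=\psi_1\oplus\psi_2$ elsewhere. Theorem~\ref{thmB} gives a lift of weight $k$ and level $\fc_1\fc_2\fn$. Its character differs from $\psi_1\psi_2$ by an everywhere unramified character of $p$-power order. Twisting by the inverse of its square root of $p$-power order corrects the character and preserves the level and the congruences.

Conversely, let $\pi$ be such a newform. At $v\mid\fn$ it has conductor exponent $1$ and unramified central character, so it is special. Hence (i) holds, and $\Sigma(\pi)$ is the set of primes dividing $\fn$.

For $v\mid p$, the representation $\rho_\pi|_{G_v}$ is crystalline with Hodge--Tate weights $0$ and $k-1\le p-2$, and $a_v$ is the trace of its crystalline Frobenius \cite{Sk}. By Fontaine--Laffaille theory \cite{FL}, the reduction of a strongly divisible lattice has two constituents of rank one, corresponding to $\chibar_2$ and $\chibar_1$. Their filtrations jump at $0$ and at $k-1$ respectively. Frobenius acts on the first by $\chibar_2(\frob_v)$ and on the second by zero. So $a_v\equiv\chibar_2(\frob_v)$, and Theorem~\ref{thmB} gives (ii).
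\end{proof}

\end{document}
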